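\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\F{\mathcal F}

\begin{document}

\title{Prescribed fundamental groups for Kakutani equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an ergodic automorphism $T$, the ratios $\mu(A)/\mu(B)$ for which the induced maps $T_A$ and $T_B$ are isomorphic form a subgroup of the positive reals. In the cases computed so far this group is either trivial or everything. We show that every countable subgroup occurs, and more generally the group of quasi-invariance of any probability measure on the positive reals. This includes groups of every Hausdorff dimension between $0$ and $1$. The automorphism can be chosen with zero entropy or with infinite entropy, the only values compatible with a nontrivial group.

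For the proof we attach a zero-entropy Poisson flow $\Pi_\nu$ to each probability measure $\nu$ on $\R\setminus\{0\}$, so that rescaling time dilates $\nu$. We show that $\Pi_{\nu'}$ is a factor of a measurable mean-one time change of $\Pi_\nu$ if and only if $\nu'\ll\nu$.
\end{abstract}

\subjclass[2020]{Primary 37A20; Secondary 37A05, 37A10, 37A35}
\keywords{Induced transformation, Kakutani equivalence, time change, fundamental group, Poisson suspension}
\maketitle

\section{Introduction}

We ask on sets of which measures an ergodic automorphism can induce a copy of itself. Let $T$ be an ergodic automorphism of a standard non-atomic probability space $(X,\mu)$. For a set $A$ of positive measure, $T_A$ denotes the first return map, with the normalized measure on $A$. Following S.~Kakutani \cite{Kak}, two automorphisms are called equivalent if they have isomorphic induced maps. They are \emph{evenly equivalent} if the two inducing sets can be taken of equal measure \cite{ORW}. The difference between these two notions is recorded by
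\[
\F(T):=\{\mu(A)/\mu(B): T_A\cong T_B\}.
\]
This is a subgroup of the multiplicative group $\R_+=(0,\infty)$, and it depends only on the Kakutani class of $T$. Its elements in $(0,1]$ are exactly the measures of the sets $A$ with $T_A\cong T$ (see Lemma \ref{lem:sections}). The definition copies that of the fundamental group of a II$_1$ factor, due to F.~Murray and J.~von Neumann \cite{MvN}, and we call $\F(T)$ the \emph{fundamental group} of $T$.

Two values are classical. If $T$ has finite positive entropy, then $\F(T)=\{1\}$ by Abramov's formula \cite{Ab}. Starting from J.~Feldman's example \cite{Fe}, D.~Ornstein, D.~Rudolph and B.~Weiss \cite{ORW} obtained zero-entropy automorphisms with $\F(T)=\{1\}$. The same property is a step in the anti-classification theorem of M.~Gerber and P.~Kunde \cite[Sect.~9.1]{GK}. At the other extreme, $\F(T)=\R_+$ when $T$ is loosely Bernoulli with zero or infinite entropy \cite{Kat,ORW}. This also holds for cross-sections of ergodic unipotent flows on quotients of semisimple groups, since such a flow is isomorphic to all of its positive rescalings. Most of these flows are not loosely Bernoulli \cite{Ra,KVW}. To our knowledge, no other group has been shown to occur.

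\begin{quest}\label{Q}
Can $\F(T)$ be different from both $\{1\}$ and $\R_+$? Can it be any prescribed countable group? Can it be uncountable without being all of $\R_+$?
\end{quest}

The corresponding questions in two neighboring subjects have been studied at length. For II$_1$ factors and equivalence relations, S.~Popa \cite{Po} realized all countable groups, and Popa and S.~Vaes \cite{PV} realized a family of uncountable ones. For an ergodic flow $\Phi$ one considers the group $I(\Phi)$ of those $c\neq0$ for which $(\Phi^{ct})$ is isomorphic to $(\Phi^t)$. K.~Fr\k{a}czek and M.~Lema\'nczyk \cite{FL} realized all countable groups as $I(\Phi)$, and A.~Danilenko and V.~Ryzhikov \cite{DR} found an uncountable meager example.

These results on flows do not decide Question \ref{Q}. They rest on spectra and joinings, which a time change does not preserve. For example, the uncountable group in \cite{DR} belongs to a two-point extension of a horocycle flow. That flow is loosely Bernoulli, so its cross-sections have fundamental group $\R_+$. We need a flow that has the prescribed self-similarities and acquires no others under any measurable time change.

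In this paper we answer all three parts of Question \ref{Q} affirmatively. The groups that we realize include all those in the main theorem of \cite{PV}. We do not obtain a full description of the possible groups. Section \ref{sec:restr} gives a necessary condition and states what remains.

Our flows are Poisson suspensions in which the particles run through one infinite measure-preserving flow, each at its own speed. Distributing the speeds according to a measure $\nu$ produces the desired self-similarities. This idea comes from Danilenko \cite{Da}, who determined the self-similarities of such flows that are induced by maps of the particle space.

The main work is to exclude all other scales, and it uses two features of the particle flow. First, the blocks of each level are assembled into blocks of the next level by a Reed--Solomon code \cite{RS}. As in \cite{ORW}, we approximate a hypothetical equivalence by a finite code. The errors of this one approximation can then be corrected at all levels, up to a short list of candidates (list recovery; see \cite{Gu}). Second, each block occurs three times, at offsets proportional to $0,1,3$. Three windows spaced at a wrong scale may share information in pairs, but nothing is shared by all three. Finner's inequality \cite{Fi} then prevents them from agreeing on the name of a block. The inequality is used in a similar way for the triangle network in \cite{RWB}. The asymmetry of $\{0,1,3\}$ also detects the direction of time, as higher-order correlations do in \cite{FKL}.

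\section{Statements of Main Results}

Let $\R^*=\R\setminus\{0\}$. For a Borel probability measure $\nu$ on $\R^*$ and $c\in\R^*$, let $c\nu$ be the image of $\nu$ under $s\mapsto cs$. The \emph{group of quasi-invariance} of $\nu$ is
\[
H(\nu):=\{c\in\R^*: c\nu\text{ is equivalent to }\nu\}.
\]
We begin with the result for automorphisms.

\begin{thm}\label{thm:auto}
For every probability measure $\nu$ on $\R_+$ there is an ergodic automorphism $T$ of zero entropy with $\F(T)=H(\nu)$. For $0<c\le1$, there is a set $A$ with $\mu(A)=c$ and $T_A\cong T$ if and only if $c\in H(\nu)$. There is also such a $T$ of infinite entropy.
\end{thm}

\begin{cor}
Every countable subgroup of $\R_+$ is the fundamental group of an ergodic automorphism of zero entropy. For every $\delta\in(0,1)$ there is such an automorphism whose fundamental group has Hausdorff dimension $\delta$.
\end{cor}

\begin{proof}
If $\nu$ is purely atomic and its set of atoms is a countable group $\Lambda$, then $H(\nu)=\Lambda$. By work of J.~Aaronson and M.~Nadkarni (\cite{AN}; see \cite[Sect.~2]{PV}), there is a $\sigma$-finite measure on $\R$ that is equal or singular to each of its translates, and whose group of invariance has Hausdorff dimension $\delta$. Take for $\nu$ the image under $\exp$ of an equivalent probability measure.
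\end{proof}

For instance, there is an automorphism that induces itself on a set of measure $c$ exactly when $c$ is a power of $1/2$. Another one does so exactly when $c$ is rational.

For a flow $\Phi=(\Phi^t)$ we write $\Phi\circ c=(\Phi^{ct})$. A time change is \emph{normalized} if its density has mean one (see Sect.~\ref{sub:time}). For ergodic $\Phi$ we put
\[
\F(\Phi):=\{c\in\R^*:\Phi\circ c\text{ is isomorphic to a normalized time change of }\Phi\}.
\]
In the version for flows we can prescribe the negative scales as well.

\begin{thm}\label{thm:flow}
For every probability measure $\nu$ on $\R^*$ there is a weakly mixing flow $\Phi$ of zero entropy such that $\F(\Phi)=H(\nu)$, and $\Phi\circ c\cong\Phi$ for every $c\in H(\nu)$. There is also such a flow of infinite entropy.
\end{thm}

Both theorems come from the following rigidity statement. Here $\Xi$ is the Poisson suspension of the flow that translates the first coordinate of $\R\times(0,\infty)$, with Lebesgue measure. It is mixing, it has infinite entropy, and $\Xi\circ c\cong\Xi$ for every $c\in\R^*$.

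\begin{thm}\label{thm:rigid}
To each probability measure $\nu$ on $\R^*$ one can assign a flow $\Pi_\nu$ so that the following hold.
\begin{itemize}
\item[(i)] $\Pi_\nu$ is weakly mixing and has zero entropy.
\item[(ii)] $\Pi_\nu\circ c\cong\Pi_{c^{-1}\nu}$ for all $c\in\R^*$. If $\nu'\ll\nu$, then $\Pi_{\nu'}$ is a factor of $\Pi_\nu$. If $\nu'$ and $\nu$ are equivalent, then $\Pi_{\nu'}\cong\Pi_\nu$.
\item[(iii)] If $\Pi_{\nu'}$ is a factor of a normalized time change of $\Pi_\nu\times\Xi$, then $\nu'\ll\nu$.
\end{itemize}
\end{thm}

\section{Preliminaries}

\subsection{Time Changes and Cross-Sections}\label{sub:time}
Let $\Phi$ be an ergodic flow on $(X,\mu)$, and let $\rho>0$ satisfy $\int\rho\,d\mu=1$. Put
\[
\tau_\rho(t,x)=\int_0^t\rho(\Phi^ux)\,du .
\]
The \emph{normalized time change} $\Phi_\rho$ is defined by $\Phi_\rho^{\tau_\rho(t,x)}x=\Phi^tx$. It preserves $\rho\mu$ and is ergodic. By the ergodic theorem, $\tau_\rho(t,x)/t\to1$ a.e.\ as $|t|\to\infty$. We have
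\begin{equation}\label{eq:compose}
(\Phi_\rho)_{\rho'}=\Phi_{\rho\rho'},\qquad(\Phi\circ c)_\rho=\Phi_\rho\circ c .
\end{equation}
It follows that $\F(\Phi)$ is a group.

We use the following standard facts about cross-sections \cite{Am,ORW}. An aperiodic ergodic flow is a special flow over an ergodic automorphism. The base $\Sigma$ of such a representation carries a finite invariant measure. Its total mass, the \emph{intensity} of $\Sigma$, is the mean number of visits to $\Sigma$ per unit time. These measures are preserved by measurable injections between cross-sections that move points along orbits. A normalized time change does not alter them, and passing to $\Phi\circ c$ with $c>0$ multiplies them by $c$. Finally, two special flows over the same automorphism, with roof functions of equal integral, are normalized time changes of each other up to isomorphism.

The next lemma is in substance contained in \cite{ORW}. We give a short proof using Loynes's construction of a stationary queue \cite{Lo}.

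\begin{lem}\label{lem:sections}
Let $\Phi$ be a special flow over an ergodic automorphism $T$. Then $\F(T)=\F(\Phi)\cap\R_+$. Every $c\le 1$ in this group is the measure of a set $A$ with $T_A\cong T$.
\end{lem}

\begin{proof}
Let $\Sigma$ be the base, $\mu$ its normalized measure and $\iota$ its intensity. Suppose that $T_A\cong T_B$, and let $c=\mu(A)/\mu(B)$. Then $A$ is a cross-section of $\Phi$, $B$ is a cross-section of $\Phi\circ c$, and both have intensity $\iota\mu(A)$. Hence $c\in\F(\Phi)$.

Conversely, let $c\in\F(\Phi)$ with $0<c<1$. Then $\Phi$ has a second cross-section $\Sigma'$, of intensity $c\iota$, whose return map is isomorphic to $T$. Along a typical orbit, let $(t_j)_{j\in\Z}$ and $(t'_k)_{k\in\Z}$ be the successive visits to $\Sigma$ and to $\Sigma'$. Put $n_k=\min\{j:t_j\ge t'_k\}$. As $k\to-\infty$ we have $n_k/k\to1/c>1$. Therefore
\[
m_k:=k+\max_{l\le k}\,(n_l-l)
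\]
is finite, and it is strictly increasing in $k$. The assignment $t'_k\mapsto t_{m_k}$ does not depend on where the two enumerations begin. It defines a measurable injection $\Sigma'\to\Sigma$ that preserves orbits and their order. Its image $A$ satisfies $\mu(A)=c$ and $T_A\cong T$. Since $\F(T)$ and $\F(\Phi)$ are closed under inversion, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:auto} and \ref{thm:flow} from Theorem \ref{thm:rigid}]
Let $\Phi$ be $\Pi_\nu$ or $\Pi_\nu\times\Xi$. This flow is weakly mixing, and its entropy is zero in the first case and infinite in the second. By (ii), $\Phi\circ c\cong\Phi$ for $c\in H(\nu)$.

Now let $c\in\F(\Phi)$. A time change of $\Pi_\nu$ lifts to $\Pi_\nu\times\Xi$. So in both cases $\Pi_{c^{-1}\nu}$ is a factor of a normalized time change of $\Pi_\nu\times\Xi$, and (iii) gives $c^{-1}\nu\ll\nu$. Since $c^{-1}\in\F(\Phi)$, we also have $c\nu\ll\nu$. Thus $c\in H(\nu)$, which proves Theorem \ref{thm:flow}. For Theorem \ref{thm:auto}, represent $\Phi$ as a special flow over $T$, and apply Lemma \ref{lem:sections} and Abramov's formula.
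\end{proof}

\subsection{Poisson Suspensions}\label{sub:Poisson}
Let $S$ be a flow that preserves a non-atomic $\sigma$-finite measure $\zeta$ on $Z$. Its \emph{Poisson suspension} acts on the configurations of the Poisson process of intensity $\zeta$ by moving each point with $S$. We call the points \emph{particles}, and we write $N_E(x)$ for the number of particles of the configuration $x$ in $E$. The variables $N_E$ with $\zeta(E)<\infty$ generate the $\sigma$-algebra. We have $N_E=N_{E'}$ with probability at least $1-\zeta(E\triangle E')$.

Suppose that $S$ has no invariant set of finite positive measure. Then $L^2(\zeta)$ contains no eigenfunction. The Koopman representation of the suspension is the symmetric Fock space over $L^2(\zeta)$, so the suspension is weakly mixing. See \cite{Ro} for these facts.

\subsection{Finner's Inequality}
We need only the following case of \cite{Fi}.

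\begin{lem}\label{lem:Finner}
Let $A_1,A_2,A_3$ be events determined by a finite family of independent random variables. Suppose that each variable is used by at most two of the events. Then
\[
\mathbb P(A_1\cap A_2\cap A_3)\le\big(\mathbb P(A_1)\,\mathbb P(A_2)\,\mathbb P(A_3)\big)^{1/2}.
\]
\end{lem}

\begin{proof}
First integrate out the variables used by only one event. This does not increase the $L^2$ norms of the three indicator functions. What remains has the form $\E[f(a,b)g(b,c)k(c,a)]$ with $a,b,c$ independent. The Cauchy--Schwarz inequality in $c$, and then in $(a,b)$, bounds this by $\|f\|_2\|g\|_2\|k\|_2$.
\end{proof}

\section{Proof of Main Results}

It remains to prove Theorem \ref{thm:rigid}.

\subsection{Construction of the flows $\Pi_\nu$}
Define
\[
h_0=8,\quad q_0=2^{30},\qquad h_{n+1}=8h_n^{11},\quad q_{n+1}=q_n^{\,h_n^2}.
\]
Since $h_n^{11}\le h_{n+1}\le h_n^{12}$, induction gives
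\begin{equation}\label{eq:growth}
h_n\ge8^{11^n},\qquad q_n\ge h_n^{10},\qquad h_n^{1/6}\le\log_2q_n\le30\,h_n^{1/5}.
\end{equation}
We write $h$ for $h_n$ when $n$ is clear from the context.

\smallskip\noindent\emph{Labels.}
Let $F_n$ be the field with $q_n$ elements, and identify $A_n=\{0,\dots,h_n^{10}-1\}$ with a subset of $F_n$. The set of \emph{$n$-labels} is $W_n=A_n\times F_n$. Identify $F_{n+1}$, as a set, with the polynomials over $F_n$ of degree less than $h_n^2$. To $w=(a,v)\in W_{n+1}$ we attach a polynomial and its graph:
\[
p_w(z)=v(z)+z^{h_n^2}a(z),\qquad\Gamma(w)=\{(\alpha,p_w(\alpha)):\alpha\in A_n\}\subset W_n .
\]
Distinct labels give distinct polynomials of degree less than $2h_n^2$. This gives the first property below. The second follows from Lagrange interpolation, after conditioning on $a$.
\begin{itemize}
\item[(R1)] If $w\ne w'$, then $|\Gamma(w)\cap\Gamma(w')|<2h_n^2$.
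\item[(R2)] If $w$ is uniformly distributed in $W_{n+1}$, then the values of $p_w$ at any $h_n^2$ distinct points are independent and uniformly distributed in $F_n$.
\end{itemize}

Let $\Omega_n$ be the set of sequences $\omega=(w_l,e_l)_{l\ge n}$ with $w_l\in W_l$, $e_l\in\{0,1,3\}$ and $w_l\in\Gamma(w_{l+1})$. We give it the following probability measure $P_n$. Each $w_l$ is uniform in $W_l$. Given the labels of higher level, $w_l$ is uniform in $\Gamma(w_{l+1})$. The $e_l$ are uniform, and independent of each other and of the labels. These requirements are consistent by (R2).

Write $\alpha_n$ for the first coordinate of $w_n$, and $\omega^+\in\Omega_{n+1}$ for $\omega$ without its first term. The map $\omega\mapsto(\alpha_n,e_n,\omega^+)$ identifies $\Omega_n$ with the product probability space $A_n\times\{0,1,3\}\times\Omega_{n+1}$.

\smallskip\noindent\emph{Towers.}
Let $Y_n=[0,h_n)\times\Omega_n$, with the measure $\kappa_n\,\mathrm{Leb}\times P_n$, where $\kappa_0=1$ and $\kappa_{n+1}=\kappa_n/(3h_n^{10})$. Divide $[0,h_{n+1})$ into $8h^{10}$ consecutive \emph{slots} of length $h=h_n$, numbered from $0$. For $\alpha=kh+r\in A_n$ with $0\le r<h$, and for $e\in\{0,1,3\}$, put
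\[
j(\alpha,e)=2h^{10}+4kh+eh+r .
\]
These numbers are distinct and lie in $[2h^{10},6h^{10})$. We say that slot number $j(\alpha,e)$ is \emph{occupied} and has \emph{index} $\alpha$. The map
\[
(b,\omega)\mapsto\big(b+j(\alpha_n,e_n)h_n,\ \omega^+\big)
\]
is a measure-preserving embedding of $Y_n$ into $Y_{n+1}$. Let $(Y,m)$ be the increasing union of the $Y_n$. Then
\begin{equation}\label{eq:mass}
m(Y_n)=\kappa_nh_n=8\,(8/3)^n=O(\log h_n).
\end{equation}

For $l>n$, the set $Y_n$ lies in the middle half of the tower $Y_l$. Translation of the coordinate $b$ therefore defines an $m$-preserving flow $\psi$ on $Y$. An \emph{$n$-block} of an orbit is a time interval in which it runs through one of the sets $[0,h_n)\times\{\omega\}\subset Y_n$. The \emph{label} of that block is $w_n(\omega)$. Blocks have two properties by construction.
\begin{itemize}
\item[(B1)] Every $n$-block lies in the middle half of an $(n+1)$-block.
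\item[(B2)] An $(n+1)$-block with label $w$ contains $3h^{10}$ $n$-blocks. They form \emph{triples}, one for each element of $\Gamma(w)$, and this element is the common label of the triple. The members of a triple are the translates of one of them by $eh^2$, $e\in\{0,1,3\}$.
\end{itemize}

\begin{defn}
Let $Z=\R^*\times(0,\infty)\times Y$, with the measure $\zeta_\nu=\nu\times\mathrm{Leb}\times m$ and the flow
\[
S^t(s,u,y)=(s,u,\psi^{t/s}y).
\]
The flow $\Pi_\nu$ is the Poisson suspension of $(Z,\zeta_\nu,S)$. We call $s$ the \emph{scale} of the particle $(s,u,y)$, and we put $Z_n=\R^*\times(0,\infty)\times Y_n$.
\end{defn}

For a particle of scale $s$, an $n$-block has length $|s|h_n$, and the offsets in a triple are $esh_n^2$.

\begin{proof}[Proof of Theorem \ref{thm:rigid}(ii) and of weak mixing]
The map $(s,u,y)\mapsto(s/c,u,y)$ carries $S\circ c$ to $S$ and $\zeta_\nu$ to $\zeta_{c^{-1}\nu}$. This gives the first claim of (ii). If $\nu'=f\nu$, discard the particles with $f(s)=0$, and send each remaining particle $(s,u,y)$ to $(s,u/f(s),y)$. This is a factor map from $\Pi_\nu$ to $\Pi_{\nu'}$. It is invertible if $f>0$ a.e.

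The set $Y_n$ fills the fraction $(3/8)^{l-n}$ of each $l$-block. For large $l$, a given particle of scale $s$ stays in one $l$-block during the time interval $[0,|s|h_l/4)$. So the time averages of $1_{Z_n}$ have lower limit $0$ on every orbit of $S$. If $E$ is an invariant set of finite measure, the ergodic theorem on $E$ gives $\zeta_\nu(E\cap Z_n)=0$ for all $n$. Hence $\zeta_\nu(E)=0$, and $\Pi_\nu$ is weakly mixing.
\end{proof}

\subsection{Orbit segments of length $h_n^2$}
A subset of $Z$ is \emph{elementary} if it has the form
\[
C\times\{(b,\omega)\in Y_l:\ a\le b<a',\ w_l(\omega)=w\},
\]
where $C$ is a Borel subset of $K'\times(0,u_0]$ for some compact $K'\subset\R^*$ and some $u_0<\infty$. We then say that its \emph{scales lie in $K'$}.

An elementary set of level $l$ is a finite disjoint union of elementary sets of level $l+1$. Moreover, elementary sets separate the points of $Z$. Thus every set of finite $\zeta_\nu$-measure can be approximated by finite disjoint unions of elementary sets. If $K$ is compact and $\nu(K)=0$, their scales can be taken to lie in a compact set disjoint from $K$.

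The next lemma describes what an orbit segment of length about $h_n^2$ depends on. Apart from a small amount of information on positions, it is a function of independent variables, each of which is visible only during one triple.

\begin{lem}\label{lem:local}
Let $E_1,\dots,E_d$ be elementary sets with scales in $K'$, let $\mathbf N=(N_{E_1},\dots,N_{E_d})$, and let $R>0$. For large $n$, put $J=\Z\cap[-Rh^2,Rh^2]$. The space of $\Pi_\nu$ can be partitioned into an exceptional set of measure $o(h^{-3})$ and $q_n^{o(1)}$ \emph{cells}, with the following property. For each cell there are at most $h^{3/2}$ random variables $\xi_k$ with values in $F_n$, and non-random sets $V_k\subset J$, such that:
\begin{itemize}
\item[(a)] conditionally on the cell, the $\xi_k$ are independent;
\item[(b)] on the cell, for each $i\in J$, $\mathbf N(\Pi_\nu^ix)$ is a function of those $\xi_k$ with $i\in V_k$;
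\item[(c)] for each $k$ there are $s\in K'$ and $t\in\R$ such that every point of $V_k$ is within $|s|h$ of $t+sh^2\{0,1,3\}$.
\end{itemize}
\end{lem}

\begin{proof}
Choose $u_0$, and take $n$ large, so that all the $E_r$ lie in $K'\times(0,u_0]\times Y_n$. During the times in $J$, a particle with scale in $K'$ moves by $O(h^2)$ along its $\psi$-orbit. This is less than $h_{n+1}/4$. By (B1), a particle that visits some $E_r$ at a time in $J$ stays in a single $(n+1)$-block throughout $J$. So only the particles in
\[
Z'=K'\times(0,u_0]\times[0,h_{n+1})\times\Omega_{n+1}
\]
matter. Such a particle $(s,u,b,\omega)$ can be in $E_r$ at time $i\in J$ only if $b+i/s$ lies in an occupied slot of $[0,h_{n+1})$.

Let $C_r$ and $[a_r,a'_r)$ be the sets that occur in the definition of $E_r$. Let
\[
\mathcal D=[0,h_{n+1}]\cap\big(\Z+\{0,a_1,a_1',\dots,a_d,a_d'\}\big).
\]
The \emph{type} of a particle in $Z'$ records which of the sets $C_r$ contain $(s,u)$, and the sign of $b+i/s-\beta$ for all $i\in J$ and $\beta\in\mathcal D$. These are $O(h^{13})$ affine functions of $(b,1/s)\in\R^2$. They have $O(h^{26})$ sign patterns, so there are at most $h^{27}$ types.

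The type determines whether $b+i/s$ lies in an occupied slot. If it does, the type also determines the index $\alpha$ of the slot. The $n$-block in that slot has label $(\alpha,p_w(\alpha))$, where $w=w_{n+1}(\omega)$, and this label determines the labels of all its sub-blocks. Hence membership in $E_r$ at time $i$ is determined by the type and by the single value $p_w(\alpha)$.

The number $N_{Z'}$ is Poisson, with mean $\lambda=O(\log h)$ by \eqref{eq:mass}. Let the exceptional set be $\{N_{Z'}>h^{1/7}\}$. Since $\E[2^{N_{Z'}}]=e^{\lambda}$, its measure is at most $e^\lambda2^{-h^{1/7}}=o(h^{-3})$. Partition its complement according to the number of particles of each type. There are at most $(h^{27}+1)^{h^{1/7}}$ cells. This is $q_n^{o(1)}$ by \eqref{eq:growth}.

Fix a cell. Enumerate the particles in $Z'$ by type, breaking ties by their coordinates $(s,u,b)$. The intensity on $Z'$ is a product measure. So, given all the coordinates $(s,u,b)$, the labels $w_{n+1}$ of the particles are independent and uniform. Introduce one variable $\xi_k=p_w(\alpha)$ for each particle and each index $\alpha$ that it visits at a time in $J$. Let $V_k$ be the set of those times. Each particle visits $O(h)$ slots, which is fewer than $h^2$. Thus (R2) gives (a), and the number of variables is $O(h^{8/7})$. We proved (b) above. For (c), take the scale $s$ of any particle of the given type, and recall that the three slots of index $\alpha$ have offsets $0,h^2,3h^2$.
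\end{proof}

\begin{proof}[Proof that $\Pi_\nu$ has zero entropy]
Consider a finite partition that is measurable with respect to some $\mathbf N$ as above. Outside a set of measure $o(1)$, its names of length $h^2$ under $\Pi_\nu^1$ take at most $q_n^{o(1)+h^{3/2}}$ values. By \eqref{eq:growth} this is $2^{o(h^2)}$, so the partition has zero entropy. Such partitions are dense among all finite partitions. This completes the proof of Theorem \ref{thm:rigid}(i).
\end{proof}

For the rest of this section, $\Phi=\Pi_\nu\times\Xi$, acting on $(X,\mu)$. A function $g$ on $X$ with finitely many values is a \emph{finite code with scales in $K'$} if it depends only on two things: the counts in finitely many elementary sets with scales in $K'$, and the restriction of the $\Xi$-configuration to a bounded set. Suppose that $K$ is compact and $\nu(K)=0$. By Sect.~\ref{sub:Poisson}, every measurable function with finitely many values agrees, off a set of arbitrarily small measure, with a finite code whose scales lie in a compact set disjoint from $K$.

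\begin{prop}\label{prop:windows}
Let $g$ be a finite code with scales in $K'$, and let $K\subset\R^*$ be a compact set disjoint from $K'$. Let $s_0\in K$, and let $\gamma>0$ satisfy
\begin{equation}\label{eq:gamma}
20\gamma<\min\Big\{1,\ \operatorname{dist}(K,K'),\ \min_{s\in K\cup K'}|s|\Big\}.
\end{equation}
Suppose that for all large $n$ and each $e\in\{0,1,3\}$ we are given a set $U_{n,e}(x)\subset W_n$. Assume that it has at most $h^3$ elements, and that it is determined by the values $g(\Phi^ix)$ for $i$ in the window
\[
J_e=\{i\in\Z:|i-es_0h^2|\le2\gamma h^2\}.
\]
Then there are sets $Q_n\subset W_n$ with $|Q_n|=o(|W_n|)$ such that
\[
\mu\{x:U_{n,0}(x)\cap U_{n,1}(x)\cap U_{n,3}(x)\not\subset Q_n\}=o(h^{-3}).
\]
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:local} to the elementary sets used by $g$, with $R=3|s_0|+1$, and fix a cell of positive measure.

We claim that no $V_k$ meets all three windows. Suppose that one does. By (c), for large $n$ there are $s\in K'$ and $f_0,f_1,f_3\in\{0,1,3\}$ such that
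\[
|es_0-(f_e-f_0)s|\le5\gamma\qquad(e=1,3).
\]
It follows that $|(f_3-f_0)-3(f_1-f_0)|\,|s|\le20\gamma<|s|$. Hence $f_3-f_0=3(f_1-f_0)$. Since $|s_0|>5\gamma$, we have $f_1\ne f_0$, and so $f_1-f_0=\pm1$. The value $-1$ would force $f_0=3$ and $f_1=2$, which is impossible. The value $1$ gives $|s_0-s|\le5\gamma$, contrary to \eqref{eq:gamma}. This proves the claim.

On the cell, $U_{n,e}$ is a function of the $\xi_k$ with $V_k\cap J_e\ne\emptyset$, and of the $\Xi$-particles that $g$ sees during $J_e$. The distances between the windows tend to infinity. For large $n$ these three groups of $\Xi$-particles therefore come from disjoint regions, and they are independent. So Lemma \ref{lem:Finner} applies, conditionally on the cell, to the three events $\{w\in U_{n,e}\}$.

Let $\pi_e(w)$ be the conditional probability that $w\in U_{n,e}$. Then $\sum_w\pi_e(w)\le h^3$. Call $w$ \emph{heavy} for the cell if $\pi_0(w)>q_n^{-1/2}$. There are at most $h^3q_n^{1/2}$ heavy labels. The conditional probability that the three sets have a common label that is not heavy is at most
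\[
\sum_{w\text{ not heavy}}\big(\pi_0(w)\pi_1(w)\pi_3(w)\big)^{1/2}
\le q_n^{-1/4}\sum_w\big(\pi_1(w)\pi_3(w)\big)^{1/2}\le q_n^{-1/4}h^3 .
\]
This is $o(h^{-3})$ by \eqref{eq:growth}, and so is the measure of the exceptional set. Let $Q_n$ consist of the labels that are heavy for at least one cell. Then $|Q_n|\le q_n^{1/2+o(1)}=o(|W_n|)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rigid}(iii)}
Let $\theta$ be a factor map from a normalized time change $\Phi_\rho$ to $\Pi_{\nu'}$, and write $\tau=\tau_\rho$. Under $\rho\mu$, the configuration $\theta(x)$ is Poisson with intensity $\zeta_{\nu'}$. After a modification on a null set, we have
\[
\theta(\Phi^tx)=\Pi_{\nu'}^{\tau(t,x)}\theta(x)
\]
for all $t$ and all $x$ in an invariant set of full measure. Suppose that $\nu'\not\ll\nu$. Choose a compact $K\subset\R^*$ with $\nu'(K)>0=\nu(K)$. Choose $\sigma\ge1$ with $\sigma^{-1}\le|s|\le\sigma$ on $K$.

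A particle $(s,u,y)$ of $\theta(x)$ is \emph{marked} if $s\in K$ and $u\le1$. From now on, a block means a block of a marked particle. We call $t$ \emph{source time} and $\tau(t,x)$ \emph{target time}. Through this correspondence we regard a block as an interval of either kind of time. An integer time always means an integer source time.

The \emph{density} of a family of blocks is the asymptotic number of its members that begin per unit time. It is the same for both kinds of time, since $\tau(t,x)/t\to1$. By the ergodic theorem for $\Pi_{\nu'}$, the family of all $n$-blocks has density
\begin{equation}\label{eq:iota}
\iota_n=\kappa_n\int_K|s|^{-1}d\nu'(s)\ \ge\ \frac{\kappa_n\nu'(K)}{\sigma}\ \ge\ \frac{\nu'(K)}{\sigma h_n},
\end{equation}
and all labels in $W_n$ occur with equal density. The subfamilies considered below are defined equivariantly under the ergodic map $\Phi^1$. Their densities therefore exist and are a.e.\ constant. The \emph{proportion} of a family of $n$-blocks is its density divided by $\iota_n$.

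Let $M_n(x)$ be the number of marked particles of $\theta(x)$ in $Z_n$. Under $\rho\mu$ it is Poisson, with mean $\lambda_n=\nu'(K)\kappa_nh_n$. By \eqref{eq:mass}, $\lambda_n\to\infty$ and $\lambda_{n+1}/h_n\to0$.

\smallskip\noindent\emph{Step 1: Controlling the time change on most blocks.}
By the ergodic theorem and Egorov's theorem, there is a set $G\subset X$, with $\rho\mu(G)$ as close to $1$ as we wish, and a nondecreasing function $\Delta(t)=o(t)$ such that
\begin{equation}\label{eq:G}
|\tau(t,x)-t|\le\Delta(|t|)\qquad(x\in G,\ t\in\R).
\end{equation}
Choose $D\ge0$ with $\Delta(t)\le t/2+D$ for all $t\geq 0$. For $x\in G$ we then have
\begin{equation}\label{eq:G2}
|t|\le2|\tau(t,x)|+2D\ \text{ for all }t,\qquad|\tau(t,x)|\le D+2\ \text{ for }|t|\le1 .
\end{equation}
Put $G_n=G\cap\{M_{n+1}\le h_n\}$. By Markov's inequality we can choose first $G$, and then $n_0$, so that for all $n\ge n_0$,
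\begin{equation}\label{eq:n0}
4\sigma^2\,\rho\mu(X\setminus G_n)^{1/2}\le\tfrac1{20},\qquad\lambda_n\ge1,\qquad h_n\ge100\sigma^2(D+2).
\end{equation}

Let $n\ge n_0$. Call an $n$-block \emph{fair} if its middle half, measured in target time, contains a source time $t$ with $\Phi^tx\in G_n$. A block that is not fair spends target time at least $h_n/(2\sigma)$ outside $G_n$. By the ergodic theorem for $\Phi_\rho$, the density of such blocks is at most
\[
\frac{2\sigma}{h_n}\int_{X\setminus G_n}M_n\,\rho\,d\mu\ \le\ \frac{2\sigma}{h_n}\cdot2\lambda_n\cdot\rho\mu(X\setminus G_n)^{1/2}.
\]
Here we used the Cauchy--Schwarz inequality and $\int M_n^2\rho\,d\mu=\lambda_n^2+\lambda_n$. By \eqref{eq:iota} and \eqref{eq:n0}, fair blocks have proportion at least $19/20$.

Consider a fair $n$-block, with $t$ as in the definition. Suppose that some marked particle is in $Z_n$ at some time of this block. Between that time and $t$, the particle moves by at most $\sigma^2h_n<h_{n+1}/4$ along its $\psi$-orbit. By (B1) it is in $Z_{n+1}$ at time $t$. Hence $M_n\le h_n$ at every time of a fair $n$-block. In particular, each time belongs to at most $h_n$ fair $n$-blocks. So for every measurable $E\subset X$,
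\begin{equation}\label{eq:count}
\begin{gathered}
\text{the fair $n$-blocks that contain an integer $i$ with $\Phi^ix\in E$}\\
\text{have density at most }h_n\,\mu(E).
\end{gathered}
\end{equation}

\smallskip\noindent\emph{Step 2: Short lists of labels.}
If $M_{n_0}(x)\le h_{n_0}$, let $g_0(x)\subset W_{n_0}$ be the set of labels $w_{n_0}$ of the marked particles of $\theta(x)$ in $Z_{n_0}$. Otherwise let $g_0(x)=\emptyset$. Since $\nu(K)=0$, there is a finite code $g$, with scales in a compact set $K'$ disjoint from $K$, such that
\begin{equation}\label{eq:approx}
\mu\{g\ne g_0\}\le\frac{\iota_{n_0}}{20\,h_{n_0}} .
\end{equation}
We may assume that the values of $g$ are subsets of $W_{n_0}$ with at most $h_{n_0}$ elements. This code stays fixed for the rest of the proof.

Put $L_{n_0}=g$, and define recursively
\[
L_n^+(x)=\bigcup_{i\in\Z,\ |i|\le3\sigma h_{n+1}}L_n(\Phi^ix),
\]
\[
L_{n+1}(x)=\big\{w\in W_{n+1}:|\Gamma(w)\cap L_n^+(x)|\ge h_n^9\big\}.
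\]
Then $L_n(x)$ is determined by the values $g(\Phi^ix)$ with $|i|\le6\sigma h_n$.

We claim that $|L_n(x)|\le h_n$ for all $n\ge n_0$. Assume this for $n$. By \eqref{eq:n0},
\[
|L_n^+(x)|\le(48\sigma h^{11}+1)h<h^{13}/2 .
\]
If $L_{n+1}(x)$ contained $h^4$ distinct labels, then (R1) would give
\[
|L_n^+(x)|\ge h^4\,(h^9-2h^2\cdot h^4)\ge h^{13}/2 .
\]
So $|L_{n+1}(x)|<h^4\le h_{n+1}$, which proves the claim.

\smallskip\noindent\emph{Step 3: The lists find most blocks of every level.}
Call an $n$-block \emph{recognized} if both of the following hold:
\begin{itemize}
\item it contains a source time $t$ with $\Phi^tx\in G$;
\item it contains an integer time $i$ such that its label belongs to $L_n(\Phi^ix)$.
\end{itemize}
Let $r_n$ be the proportion of recognized $n$-blocks.

Take a fair $n_0$-block, with $t$ as in the definition, and let $i=\lfloor t\rfloor$. By \eqref{eq:G2}, the target times of $i$ and $t$ differ by at most $D+2<h_{n_0}/(4\sigma)$. So $i$ lies in the block. At that time $M_{n_0}\le h_{n_0}$, and hence the label of the block belongs to $g_0(\Phi^ix)$. The block is therefore recognized unless $g(\Phi^ix)\ne g_0(\Phi^ix)$. From \eqref{eq:count} and \eqref{eq:approx} we get $r_{n_0}\ge18/20$.

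Next, suppose that an $(n+1)$-block with label $w$ contains at least $3h^9$ recognized $n$-blocks. Then it contains a visit to $G$. By \eqref{eq:G2}, its length in source time is at most $2\sigma h_{n+1}+4D\le3\sigma h_{n+1}$. By (B2), its recognized $n$-blocks carry at least $h^9$ distinct elements of $\Gamma(w)$. For any integer time $i$ in the $(n+1)$-block, all these elements lie in $L_n^+(\Phi^ix)$. Thus $w\in L_{n+1}(\Phi^ix)$, and the $(n+1)$-block is recognized.

So in an $(n+1)$-block that is not recognized, the fraction of recognized $n$-blocks is less than $3h^9/(3h^{10})=1/h_n$. This gives $r_n\le r_{n+1}+1/h_n$. Since $\sum_{n\ge n_0}1/h_n\le2/h_{n_0}\le1/20$, we conclude that
\begin{equation}\label{eq:rec}
r_n\ge17/20\qquad\text{for all }n\ge n_0 .
\end{equation}

\smallskip\noindent\emph{Step 4: The contradiction.}
Choose $\gamma$ as in \eqref{eq:gamma}. Choose a finite set $K_0\subset K$ such that every point of $K$ is within $\gamma/6$ of $K_0$. For $s_0\in K_0$ and $e\in\{0,1,3\}$, put
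\[
U^{s_0}_{n,e}(x)=\bigcup_{i\in\Z,\ |i-es_0h^2|\le\gamma h^2}L_n(\Phi^ix).
\]
By Step 2, these sets satisfy the hypotheses of Proposition \ref{prop:windows} for large $n$. Apply the proposition to each $s_0\in K_0$ and take unions. We obtain $Q_n\subset W_n$ with $|Q_n|=o(|W_n|)$ such that the set
\[
X_n=\big\{x:\ U^{s_0}_{n,0}(x)\cap U^{s_0}_{n,1}(x)\cap U^{s_0}_{n,3}(x)\not\subset Q_n\text{ for some }s_0\in K_0\big\}
\]
satisfies $\mu(X_n)=o(h^{-3})$.

Call an $n$-block \emph{good} if it is fair and recognized, and its label is not in $Q_n$. Labels are equidistributed, so by Step 1 and \eqref{eq:rec}, good blocks have proportion at least $3/4$ for large $n$. Hence at least a quarter of all triples consist of three good blocks. These triples have density at least $\iota_n/12$.

Take such a triple, with label $w$, and let $s\in K$ be the scale of its particle. For $e\in\{0,1,3\}$, choose an integer time $i_e$ in the member with offset $esh^2$ such that $w\in L_n(\Phi^{i_e}x)$. The member with offset $0$ contains a time $t$ with $\Phi^tx\in G$. We have
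\[
|\tau(i_e,x)-\tau(t,x)-esh^2|\le\sigma h .
\]
Apply \eqref{eq:G2} at the point $\Phi^tx$ to get $|i_e-t|=O(h^2)$. Then \eqref{eq:G} gives
\[
i_e-i_0=esh^2+o(h^2),
\]
uniformly over all such triples. Choose $s_0\in K_0$ with $|s-s_0|\le\gamma/6$. For large $n$ we get $|i_e-i_0-es_0h^2|\le\gamma h^2$. Therefore $w$ belongs to all three sets $U^{s_0}_{n,e}(\Phi^{i_0}x)$. Since $w\notin Q_n$, it follows that $\Phi^{i_0}x\in X_n$.

Thus each of these triples has a fair member that contains an integer $i_0$ with $\Phi^{i_0}x\in X_n$. By \eqref{eq:count},
\[
\iota_n/12\ \le\ h_n\,\mu(X_n)=o(h_n^{-2}).
\]
This contradicts \eqref{eq:iota}. Hence $\nu'\ll\nu$, and the proof of Theorem \ref{thm:rigid} is complete. \qed

\section{A Restriction on Fundamental Groups}\label{sec:restr}

Not every subgroup of $\R_+$ is a fundamental group. A subgroup of $\R^*$ is \emph{Polishable} if it is the image of a Polish group under a continuous homomorphism. Such a subgroup is a Borel set, so it either contains $\R_+$ or has Lebesgue measure zero. The following argument adapts \cite[Prop.~1.3]{DR} to time changes.

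\begin{prop}
For every ergodic flow $\Phi$, the group $\F(\Phi)$ is Polishable. Consequently $\F(T)$ is Polishable for every ergodic automorphism $T$.
\end{prop}

\begin{proof}
Realize $\Phi$ as a continuous flow on a Polish space $X$, with invariant measure $\mu$. Let $\mathcal N$ be the group of nonsingular automorphisms $\theta$ of $(X,\mu)$, and put $\theta'=d(\mu\circ\theta)/d\mu$. The group $\mathcal N$ is Polish in the strong topology of the operators $f\mapsto\theta'\cdot f\circ\theta$ on $L^1(\mu)$.

Let $\mathcal G\subset\mathcal N\times\R^*$ consist of the pairs $(\theta,c)$ for which $\theta$ is an isomorphism from $\Phi_{\theta'}$ to $\Phi\circ c$. Equivalently, for each $t$,
\begin{equation}\label{eq:closed}
\theta(\Phi^tx)=\Phi^{c\,\tau_{\theta'}(t,x)}\theta(x)\quad\text{for a.e. }x.
\end{equation}
By \eqref{eq:compose} and the chain rule, $\mathcal G$ is a subgroup. Suppose that $\theta_k\to\theta$ in $\mathcal N$. Then $\theta_k\to\theta$ in measure and $\theta_k'\to\theta'$ in $L^1$. Hence $\tau_{\theta_k'}(t,\cdot)\to\tau_{\theta'}(t,\cdot)$ in $L^1$ for each $t$. So \eqref{eq:closed} passes to limits, and $\mathcal G$ is closed.

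Any isomorphism $\theta$ from $\Phi_\rho$ to $\Phi\circ c$ has $\theta'=\rho$. Thus $\F(\Phi)$ is the image of the Polish group $\mathcal G$ under $(\theta,c)\mapsto c$. For $\F(T)$, restrict to $c>0$ and use Lemma \ref{lem:sections}.
\end{proof}

The fundamental groups of ergodic automorphisms therefore include all groups of quasi-invariance in $\R_+$, and they are all Polishable. We have not determined whether every Polishable subgroup of $\R_+$ occurs.

\end{document}
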